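\documentclass[a4paper,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\rd}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\lmb}{\lambda}
\newcommand{\gmm}{\gamma}
\newcommand{\bD}{\mathbf D}
\newcommand{\bH}{\mathbf H}
\newcommand{\bI}{\mathbf I}
\newcommand{\bS}{\mathbf S}
\newcommand{\bd}{\mathbf d}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sL}{\mathsf L}
\newcommand{\dH}{\dot H^1_m}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\weakto}{\rightharpoonup}
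\renewcommand{\Re}{\mathrm{Re}}
\renewcommand{\Im}{\mathrm{Im}}

\begin{document}
\title[Soliton resolution for CSS in $L^2$]{Soliton resolution for equivariant self-dual Chern--Simons--Schr\"odinger equation in the critical space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove soliton resolution for the equivariant self-dual Chern--Simons--Schr\"odinger equation for all data in the scaling-critical space $L^2$. A maximal solution either scatters or splits, continuously in time, into one modulated soliton and a radiation. For global solutions of finite energy the splitting holds in $H^1$. This removes the regularity and decay assumptions from a theorem of Kim, Kwon, and Oh, and answers their question. The main step is a spacetime bound for the distance from the solution to the solitons and zero, which depends only on the mass. It comes from a virial functional truncated in the spectrum of the scaling generator.
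\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper describes the asymptotic behavior of all equivariant solutions of finite mass to the self-dual Chern--Simons--Schr\"odinger equation. The main result (Theorem \ref{thm:main}) is soliton resolution with no assumption on the size, regularity, or decay of the data.

The model is due to Jackiw and Pi \cite{JP}. In the Coulomb gauge, for a field $u(t,r)e^{im\theta}$ on $\R^2$ with $m\in\mathbb Z$, it reads
\begin{equation}\tag{CSS}\label{CSS}
i(\rd_t+iA_t[u])u+\rd_r^2u+\frac1r\rd_ru-\Big(\frac{m+A_\theta[u]}r\Big)^2u+|u|^2u=0,
\end{equation}
where
\[
A_\theta[u]=-\frac12\int_0^r|u|^2r'dr',\qquad A_t[u]=-\int_r^\infty(m+A_\theta[u])|u|^2\frac{dr'}{r'}.
\]
Write $\int f=2\pi\int_0^\infty f\,rdr$. The flow conserves the \emph{mass} $M[u]=\int|u|^2$ and, when it is finite, the \emph{energy}
\[
E[u]=\frac12\int|\bD_uu|^2,\qquad \bD_u\coloneqq\rd_r-\frac{m+A_\theta[u]}r.
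\]
It is invariant under phase rotations, the $L^2$-scaling $u\mapsto\lmb^{-1}u(t/\lmb^2,r/\lmb)$, and the \emph{pseudoconformal transform}
\[
[\mathcal Cu](t,r)=\frac1{|t|}e^{ir^2/4t}u\Big(-\frac1t,\frac r{|t|}\Big).
\]
Regular and localized solutions obey the \emph{virial identity}
\begin{equation}\label{eq:virial}
\rd_t\int\Im(\bar u\,r\rd_ru)=4E[u].
\end{equation}

That the energy is a square is the \emph{self-duality} of \eqref{CSS}. Nonzero states of zero energy exist only for $m\ge0$. They are the static solitons
\[
Q_{\lmb,\gmm}(r)=\frac{e^{i\gmm}}\lmb Q\Big(\frac r\lmb\Big),\qquad Q(r)=\sqrt8(m+1)\frac{r^m}{1+r^{2m+2}}.
\]
We let $\cQ$ consist of $0$ and all $Q_{\lmb,\gmm}$ when $m\ge0$, and set $\cQ=\{0\}$ when $m<0$.

We recall what is known for large data. Liu and Smith \cite{LS} developed the $L^2$ Cauchy theory and proved scattering for $m\ge0$ and $M[u]<M[Q]$. Li and Liu \cite{LL} classified the finite energy solutions with $M[u]=M[Q]$. For constructions and rigidity of blow-up above this threshold, see \cite{KKO2,KKO3,Kim} and the references there.

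The closest work to ours is that of Kim, Kwon, and Oh \cite{KKO}. They proved soliton resolution for $H^1$-solutions that blow up in finite time, and for global solutions with $u,\nabla u,ru\in L^2$. They posed the cases of global $H^1$-solutions and of $L^2$-solutions as an open problem. Dodson obtained two results in this direction for $m\ge1$. One is a Liouville theorem for $H^1$-solutions whose mass stays uniformly localized \cite{D1}. The other says that a nonscattering $L^2$-solution with $M[u]<2M[Q]$ converges weakly to $Q$, modulo symmetries, along some sequence of times \cite{D2}.

We solve the problem in full. Let $\Delta^{(k)}=\rd_r^2+\frac1r\rd_r-\frac{k^2}{r^2}$, and let $H^s_k$ be the space of radial parts of $k$-equivariant functions in $H^s(\R^2)$.

\begin{thm}[Soliton resolution for equivariant $L^2$-data]\label{thm:main}
Let $m\ge0$, and let $u$ be an $L^2$-solution to \eqref{CSS} with forward maximal time $T\le+\infty$. Suppose that $u$ does not scatter forwards in time. Then there are $t_0<T$ and locally absolutely continuous $\lmb:[t_0,T)\to(0,\infty)$ and $\gmm:[t_0,T)\to\R/2\pi\mathbb Z$ with the following properties.
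\begin{itemize}
\item (Finite-time blow-up solutions) If $T<+\infty$, there is $z^*\in L^2$ such that, as $t\to T$,
\begin{equation}\label{eq:finite}
u(t)-Q_{\lmb(t),\gmm(t)}\to z^*\text{ in }L^2,\qquad\lmb(t)=o(\sqrt{T-t}).
\end{equation}
\item (Global solutions) If $T=+\infty$, there is $u^*\in L^2$ such that, as $t\to+\infty$,
\begin{equation}\label{eq:global}
u(t)-Q_{\lmb(t),\gmm(t)}-e^{it\Delta^{(-m-2)}}u^*\to0\text{ in }L^2,\qquad\lmb(t)=o(\sqrt t).
\end{equation}
\item (Spacetime bounds) In both cases,
\begin{equation}\label{eq:bounds}
\int_{t_0}^T\Big(\|u-Q_{\lmb,\gmm}\|_{L^4}^4+|\lmb_t|^2+\lmb^2|\gmm_t|^2\Big)dt\le C(m,M[u]).
\end{equation}
\item (Global solutions of finite energy) If $T=+\infty$ and $u$ is an $H^1_m$-solution, then $u^*\in H^1_{-m-2}$, the convergence in \eqref{eq:global} holds in $H^1_m$, and $E[u]=\frac12\|u^*\|_{\dot H^1_{-m-2}}^2$.
\end{itemize}
When $m<0$, every $L^2$-solution is global and scatters. By time reversal, the same statements hold backwards in time.
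\end{thm}

The proof rests on an a priori estimate.

\begin{thm}[Strichartz bound modulo solitons]\label{thm:strichartz}
Let $m\in\mathbb Z$ and $M>0$. Every $L^2$-solution $u$ to \eqref{CSS} on an interval $I$ with $M[u]\le M$ satisfies
\[
\int_I\inf_{q\in\cQ}\|u(t)-q\|_{L^4}^4\,dt\le C(m,M).
\]
\end{thm}

\begin{rem}[The case $m<0$]
Here Theorem \ref{thm:strichartz} bounds $\|u\|_{L^4_{t,x}}$, which proves Theorem \ref{thm:main} for $m<0$. It is remarked in \cite{D2} that scattering in this case also follows from the argument of \cite{LS}. The main content of this paper is the case $m\geq0$.
\end{rem}

\begin{rem}[Threshold solutions]
The radiation has mass $M[u]-M[Q]$. Hence a nonscattering $L^2$-solution of mass $M[Q]$ converges strongly to $Q$, modulo symmetries, along all times. This was left open in \cite{D2}.
\end{rem}

\begin{rem}[Bounds for the scale]
For $T<+\infty$, \eqref{eq:bounds} and Hardy's inequality give $\int^T\lmb^2(T-t)^{-2}dt<\infty$. This excludes the log-log rate of the mass-critical NLS, and even the rate $\lmb\sim\sqrt{(T-t)/|\log(T-t)|}$. For universal bounds on the blow-up rate of $L^2$-solutions to NLS, see Kwak and Kwon \cite{KK}. We do not know whether our bounds on $\lmb$ are sharp in $L^2$. Under the stronger hypotheses of \cite{KKO}, better bounds are proved there, such as $\lmb\lesssim T-t$ for finite energy.
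\end{rem}

\begin{rem}[Topology of the convergence]
The $H^1$-convergence has no counterpart for finite-time blow-up. For $m\ge1$, the solution $\mathcal CQ$ has finite positive energy and $z^*=0$.
\end{rem}

\noindent\textbf{Strategy of the proof.}
We take from \cite{KKO} the nonlinear coercivity of energy (Lemma \ref{lem:KKO}) and the pseudoconformal reduction to finite-time blow-up. In \cite{KKO}, closeness to a soliton comes from conservation of energy, which is unavailable in $L^2$. We replace it by a time-integrated estimate modeled on \eqref{eq:virial}.

\emph{1. Pointwise bound.} Every solution satisfies $|u|\lesssim r^{-1}+Z(t)r^{-1/2}$, where $Z\in L^4$ on the whole lifespan. We prove this by following outgoing waves forwards in time and incoming waves backwards. That device is due to Tao \cite{Tao} and Killip, Tao, and Visan \cite{KTV}, and was used for \eqref{CSS} in \cite{LS}.

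\emph{2. Truncated virial functional.} In \eqref{eq:virial} we replace the scaling generator $\Lambda$ by a bounded function of $\Lambda$, which is close to $\Lambda$ on the part $|\Lambda|\ll K$ of the spectrum. The resulting functional is controlled by the mass and is still scale invariant. Bounded functions of $\Lambda$ appear as propagation observables in work of Soffer and of Liu and Soffer; see \cite{LiuSoffer}. As in the $I$-method \cite{CKSTT}, we work with the energy of a smoothed solution, which here is the main term of the time derivative. The pointwise bound controls the errors.

\emph{3. Correction near solitons.} Near $\cQ$, the energy is quadratic in the distance to $\cQ$, whereas the truncation error is linear in it. We add a scale-invariant correction that cancels the linear part on all of $\cQ$ at once. The remaining errors are absorbed for large $K$, and Theorem \ref{thm:strichartz} follows.

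\emph{4. Resolution.} The spacetime bound shows that at most the mass $M[Q]$ concentrates, and that every nonzero weak limit of the rescaled singular part is a soliton. Connectedness then gives convergence along all times.

\medskip
\noindent\textbf{Organization of the paper.}
Section \ref{sec:prelim} fixes notation and states the results we quote. Section \ref{sec:pointwise} proves the pointwise bound. Theorem \ref{thm:strichartz} is proved in Section \ref{sec:virial}, and Theorem \ref{thm:main} in Section \ref{sec:resolution}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Implicit constants may depend on $m$ and on an upper bound $M$ for the mass. They never depend on the time interval or on the parameter $K$ of Section \ref{sec:virial}.

The spaces $L^p$ are taken with respect to $2\pi rdr$, and $(f,g)_r=\int\Re(\bar fg)$. The spaces $\sL^p$ are taken with respect to $dr$ on $\R$ or on an indicated interval. We put $\bH=-\Delta^{(m)}$ and $(f,g)_{\dH}=(\rd_rf,\rd_rg)_r+m^2(f/r,g/r)_r$. Fix a smooth even $\chi:\R\to[0,1]$ equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

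Let $\Lambda=r\rd_r+1$ and $U_af=e^af(e^a\cdot)$, so that $\rd_aU_a=\Lambda U_a$. For $p=(\lmb,\gmm)$ we write $f_p=\lmb^{-1}e^{i\gmm}f(\cdot/\lmb)$. The inverse operation is denoted by $f^\flat$ when $p$ is understood. Distances between parameters are measured in $(\log\lmb,\gmm)$. We use the norms
\[
\|\phi\|_*=\sum_{j=0}^2\|r^{j-1}\rd_r^j\phi\|_{L^2},\qquad\|f\|_q=\|f\|_{\dH}+\Big\|\frac f{r+\lmb}\Big\|_{L^2}\quad(q=Q_{\lmb,\gmm}).
\]
For $q=0$ we set $\lmb=\infty$, so that terms containing $(r+\lmb)^{-1}$ vanish. Since $Q_{\lmb,\gmm}\weakto0$ as $|\log\lmb|\to\infty$, the set $\cQ$ is weakly sequentially closed in $L^2$.

\subsection{The nonlinearity}
Equation \eqref{CSS} can be written as $i\rd_tu=\bH u+\cN(u)$, where $\cN(u)=(V-|u|^2)u$ and $V=r^{-2}(2mA_\theta+A_\theta^2)+A_t$. From the definitions,
\begin{equation}\label{eq:V}
|V|\lesssim r^{-2},\qquad|\rd_rV|\lesssim r^{-3}+r^{-1}|u|^2.
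\end{equation}
Define $\cM_1(f_1,\dots,f_4)=\int\Re(\bar f_1f_2)\Re(\bar f_3f_4)$ and, for $k=2,3$,
\[
\cM_k(f_1,\dots,f_{2k})=\int_{(\R^2)^k}\frac{\prod_{j=1}^k\Re(\bar f_{2j-1}f_{2j})(|x_j|)}{\max_j|x_j|^2}\,dx_1\cdots dx_k.
\]
By H\"older's and Hardy's inequalities, these forms are bounded by the $L^4$-norms of any two pairs of arguments times the $L^2$-norms of the remaining pair, if there is one. Expanding the energy and using Fubini's theorem, we get
\[
E[u]=\tfrac12\|u\|_{\dH}^2+\cP(u),\qquad\cP(u)=\Big(-\tfrac14\cM_1-\tfrac m{8\pi}\cM_2+\tfrac1{96\pi^2}\cM_3\Big)(u,\dots,u).
\]
Thus $\cP$ is a continuous polynomial on $L^2\cap L^4$. We have $\cP'(u)g=(\cN(u),g)_r$ and $\|\cN(u)\|_{L^{4/3}}\lesssim\|u\|_{L^4}^3$. Differentiating $\cP(U_af)=e^{2a}\cP(f)$ gives
\begin{equation}\label{eq:euler}
\cP'(f)\Lambda f=2\cP(f)\qquad\text{if }f,\Lambda f\in L^2\cap L^4.
\end{equation}
For $u\in L^2\cap L^4$ and $\phi\in H^2_m$ we set $E'[u]\phi=(u,\bH\phi)_r+\cP'(u)\phi$. Every $q\in\cQ$ satisfies $E[q]=0$ and $\bH q+\cN(q)=0$.

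\subsection{Cauchy theory}
An \emph{$L^2$-solution} on $I$ is a function in $C(I;L^2)\cap L^4_{\mathrm{loc}}(I;L^4)$ that satisfies Duhamel's formula. We use the following facts from \cite[Section 2]{LS}. Each $L^2$ datum has a unique maximal solution, the mass is conserved, and the existence time is locally uniform in the datum. If the $L^4_{t,x}$-norm is finite up to the maximal time $T$, then $T=+\infty$ and the solution scatters. The transform $\mathcal C$ preserves $L^2$-solutions and their $L^4_{t,x}$-norms. An \emph{$H^1_m$-solution} is in addition continuous in $H^1_m$, and it conserves energy.

Every $L^2$-solution satisfies
\begin{equation}\label{eq:weighted}
r^{1/2}u\in L^4_{\mathrm{loc}}(I;L^\infty).
\end{equation}
This is the weighted Strichartz estimate of \cite{KTV}. Indeed, the bound $|J_m(y)|\lesssim y^{-1/2}$ for Bessel functions shows that the kernel of $e^{it\Delta^{(m)}}$ is $O((|t|rr')^{-1/2})$. The $TT^*$ argument gives \eqref{eq:weighted} for free waves, and the Christ--Kiselev lemma \cite{CK} handles the forcing $\cN(u)\in L^{4/3}_{t,x}$.

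\subsection{Coercivity of energy}

\begin{lem}[Nonlinear coercivity; \cite{KKO}]\label{lem:KKO}
For every $f\in H^1_m$ with $M[f]\le M$ there is $q\in\cQ$ such that $\|f-q\|_q\lesssim\sqrt{E[f]}$.
\end{lem}

For $m<0$ this is \cite[Lemma 3.1]{KKO}. For $m\ge0$, \cite[Proposition 4.1]{KKO} provides $\alpha^*(M)>0$ with the following property. If $f\ne0$ and $\sqrt{E[f]}\le\alpha^*\|f\|_{\dH}$, then $f=[Q+\eps]_{\lmb,\gmm}$ with $\|\eps\|_{\dot{\mathcal H}^1_m}\lesssim\lmb\sqrt{E[f]}$. The adapted norm $\dot{\mathcal H}^1_m$ of that paper dominates $\|\cdot\|_Q$, so the lemma follows by scaling. In the remaining case take $q=0$.

\section{A pointwise bound}\label{sec:pointwise}

\begin{prop}[Pointwise bound]\label{prop:pointwise}
Let $u$ be an $L^2$-solution on $I$ with $M[u]\le M$. There is $Z\ge0$ with $\|Z\|_{L^4(I)}\lesssim1$ such that, almost everywhere,
\begin{equation}\label{eq:pointwise}
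|u(t,r)|\lesssim r^{-1}+Z(t)r^{-1/2}.
\end{equation}
\end{prop}

We work on the line. Let $P_{\le N}$ be the Fourier multiplier with symbol $\chi(\xi/N)$, and set $P_N=P_{\le2N}-P_{\le N}$ and $P_{>N}=1-P_{\le N}$. Let $P^\pm$ be the projections to $\pm\xi>0$. Fix a smooth $\kappa$ with $\kappa=0$ for $r\le\frac14$ and $\kappa=1$ for $r\ge\frac12$, and put $\kappa_\rho=\kappa(\cdot/\rho)$. The decay of the kernel of $P_{\le N}$ gives
\begin{equation}\label{eq:mismatch}
\|P_{\le N}((1-\kappa_\rho)f)\|_{\sL^2(\rho,\infty)}\lesssim(N\rho)^{-1}\|f\|_{\sL^2}.
\end{equation}

\begin{lem}[High frequencies are almost free]\label{lem:inout}
Let $J=[t_1,t_2]$. Let $\psi\in C(J;\sL^2)$ vanish for $r<0$ and solve $(i\rd_t+\rd_r^2)\psi=F$ for $r>\frac18$. Assume that
\[
\|\psi(t)\|_{\sL^2}\le B,\qquad\|F(t)\|_{\sL^1(\rho,\infty)}\le a(t)/\rho\quad\text{for all }\rho\ge\tfrac18,
\]
where $\|a\|_{L^4(J')}\le B$ for every interval $J'\subset J$ of length at most $1$. Set
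\begin{equation}\label{eq:lin}
\psi_\lin(t)=P^-e^{i(t-t_1)\rd_r^2}\psi(t_1)+P^+e^{i(t-t_2)\rd_r^2}\psi(t_2).
\end{equation}
Then, for $t\in J$ and $N\ge1$,
\[
\|P_{>N}(\psi-\psi_\lin)(t)\|_{(\sL^2\cap\sL^\infty)(1,\infty)}\lesssim N^{-1/4}B.
\]
\end{lem}

\begin{proof}
By dyadic summation, it suffices to prove the bound with $P^\pm P_N$ in place of $P_{>N}$. Time reversal with complex conjugation exchanges the two signs, so we consider $P^+P_N$. Take $g\in C_c^\infty(1,\infty)$ with $\|g\|_{\sL^1}\le1$ or $\|g\|_{\sL^2}\le1$. Set $\phi(s)=e^{is\rd_r^2}P^+P_Ng$ and $\tau=t_2-t$. With the complex $\sL^2$ pairing, we must estimate
\[
X\coloneqq\langle P^+P_N(\psi-\psi_\lin)(t),g\rangle=\langle\psi(t),\phi(0)\rangle-\langle\psi(t_2),\phi(\tau)\rangle.
\]

Let $s\ge0$ and $\rho(s)=\frac12(1+Ns)$. For $r\le\rho(s)$, $r'\ge1$, and $N\le\xi\le4N$, the $\xi$-derivative of the phase $(r-r')\xi-s\xi^2$ has modulus at least $\frac12(r'+Ns)$. Four integrations by parts give
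\begin{equation}\label{eq:nonstat}
|\phi(s,r)|+|\rd_r\phi(s,r)|\lesssim\int_1^\infty\frac{N^2|g(r')|\,dr'}{N^4(r'+Ns)^4}\lesssim N^{-2}\rho(s)^{-3}\qquad(r\le\rho(s)).
\end{equation}
The equation yields
\[
\rd_s\langle\psi(t+s),\kappa\phi(s)\rangle=i\langle\psi,2\kappa'\rd_r\phi+\kappa''\phi\rangle-i\langle F,\kappa\phi\rangle.
\]
We integrate over $[0,\tau]$. We apply \eqref{eq:nonstat} to the terms with $\kappa'$ or $\kappa''$, to the endpoint terms with $1-\kappa$, and to the part of $\langle F,\kappa\phi\rangle$ where $r\le\rho(s)$. This gives
\begin{align*}
|X|&\lesssim N^{-2}B+\int_0^\tau a(t+s)\rho(s)^{-1}\|\phi(s)\|_{\sL^\infty}ds\\
&\lesssim N^{-2}B+B\sum_{k\ge0}\|\rho^{-1}\phi\|_{L^{4/3}([k,k+1];\sL^\infty)}.
\end{align*}
If $\|g\|_{\sL^1}\le1$, then $\|\phi(s)\|_{\sL^\infty}\lesssim s^{-1/2}$. The term $k=0$ is then $O(N^{-1/4})$, and the others are $O(N^{-1}k^{-3/2})$. If $\|g\|_{\sL^2}\le1$, then $\|\phi\|_{L^4(\R;\sL^\infty)}\lesssim1$ by the Strichartz estimate. By H\"older's inequality, the sum is then bounded by the $\ell^{4/3}_k$-norm of $\|\rho^{-1}\|_{L^2(k,k+1)}$, which is $O(N^{-1/2})$. The lemma follows by duality.
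\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pointwise}]
Extend $\psi=r^{1/2}u$ by zero to $r<0$. For $r>0$,
\begin{equation}\label{eq:psi}
(i\rd_t+\rd_r^2)\psi=W\psi,\qquad W=(m^2-\tfrac14)r^{-2}+V-r^{-1}|\psi|^2.
\end{equation}
By \eqref{eq:V}, $\|W\|_{\sL^1(\rho,\infty)}\lesssim\rho^{-1}$ for all $\rho>0$. Fix $J=[t_1,t_2]\subset I$, define $\psi_\lin$ by \eqref{eq:lin}, and set
\[
B_*=\sup_{\rho>0}\ \sup_{J'\subset J,\,|J'|\le\rho^2}\|\psi\|_{L^4(J';\sL^\infty(\rho,\infty))},
\]
where $J'$ ranges over intervals. This quantity is scale invariant, and it is finite by \eqref{eq:weighted}. Lemma \ref{lem:inout} applies to $\rho^{1/2}\psi(\rho^2t,\rho r)$, with $a(t)$ a multiple of its $\sL^\infty(\frac18,\infty)$-norm and $B\lesssim1+B_*$. Thus $f=P_{>N/\rho}(\psi-\psi_\lin)(t)$ satisfies
\begin{equation}\label{eq:high}
\|f\|_{\sL^2(\rho,\infty)}+\rho^{1/2}\|f\|_{\sL^\infty(\rho,\infty)}\lesssim N^{-1/4}(1+B_*).
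\end{equation}
Bernstein's inequality for the low frequencies now gives
\[
\|\psi(t)\|_{\sL^\infty(\rho,\infty)}\le\|\psi_\lin(t)\|_{\sL^\infty}+C\rho^{-1/2}(N^{1/2}+N^{-1/4}B_*).
\]
Since $\|\psi_\lin\|_{L^4\sL^\infty}\lesssim1$, we obtain $B_*\lesssim N^{1/2}+N^{-1/4}B_*$. A large choice of $N$ shows that $B_*\lesssim1$. Hence, for some $C_0$ independent of $J$, the function
\[
Z(t)=\sup_{\rho>0}\big(\|\psi(t)\|_{\sL^\infty(\rho,\infty)}-C_0\rho^{-1/2}\big)_+
\]
is at most $\|\psi_\lin(t)\|_{\sL^\infty}$ on $J$. Letting $J$ increase to $I$ completes the proof.
\end{proof}

The same estimates give convergence outside the parabolic region. For the radial mass-critical NLS, a stronger statement of this type is \cite[Theorem 1.2(1)]{KK}.

\begin{lem}[Outer $L^2$-convergence]\label{lem:outer}
Let $u$ be an $L^2$-solution on $[t_1,T)$ with $T<\infty$. Then $u(t)$ converges weakly in $L^2$ to some $z^*$ as $t\to T$, and
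\[
\lim_{R\to\infty}\limsup_{t\to T}\|u(t)-z^*\|_{L^2(r>R\sqrt{T-t})}=0.
\]
\end{lem}

\begin{proof}
By \eqref{eq:pointwise}, $|W|\lesssim r^{-2}+Z^2r^{-1}$. So $\rd_t\langle\psi,g\rangle$ is integrable up to $T$ for each $g\in C_c^\infty(0,\infty)$, and $\psi(t)$ has a weak limit $\psi(T)=r^{1/2}z^*$. As $t_2\to T$, the wave \eqref{eq:lin} converges weakly to $e^{it\rd_r^2}\psi_0$ for a fixed $\psi_0\in\sL^2$. By \eqref{eq:high} and weak lower semicontinuity,
\[
\|P_{>N/\rho}\psi(t)\|_{\sL^2(\rho,\infty)}\lesssim N^{-1/4}+\|P_{>N/\rho}\psi_0\|_{\sL^2}\qquad(t_1\le t\le T).
\]
Next, \eqref{eq:psi} and the identity $\kappa_\rho\rd_r^2\psi=\rd_r^2(\kappa_\rho\psi)-2\rd_r(\kappa_\rho'\psi)+\kappa_\rho''\psi$ give
\[
\|\rd_tP_{\le N/\rho}(\kappa_\rho\psi)\|_{\sL^2}\lesssim N^2\rho^{-2}+Z^2\rho^{-1}.
\]
Fix $t$, take $\rho=R\sqrt{T-t}$, and integrate over $[t,T]$. Together with \eqref{eq:mismatch}, the two estimates show that
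\[
\limsup_{t\to T}\|\psi(t)-\psi(T)\|_{\sL^2(R\sqrt{T-t},\infty)}\lesssim N^{-1/4}+N^2R^{-2}+R^{-1}.
\]
Now take $N=R^{1/2}$.
\end{proof}

\section{Proof of Theorem \ref{thm:strichartz}}\label{sec:virial}

We prove a slightly stronger statement.

\begin{prop}[Spacetime estimates]\label{prop:spacetime}
Let $u$ be an $L^2$-solution on $I$ with $M[u]\le M$. There is $\Theta\geq 0$ with $\|\Theta\|_{L^2(I)}\lesssim1$ such that, for almost every $t$,
\begin{gather}
\inf_{q\in\cQ}\|u(t)-q\|_{L^4}^2\le\Theta(t),\label{eq:A}\\
|E'[u(t)]\phi|\le\Theta(t)\|\phi\|_*\qquad\text{for all }\phi\in C_c^\infty(0,\infty).\label{eq:B}
\end{gather}
\end{prop}

The proof takes four lemmas. They involve a parameter $K\ge10$, which will be fixed in terms of $m$ and $M$.

\subsection{Truncation of the scaling generator}
Define
\[
\bI f=\int_0^\infty f(e^h\cdot)\,Ke^{-Kh}dh,\qquad\bS f=\int_0^\infty\Big(\frac1{2\sinh h}\int_{-h}^hU_af\,da\Big)Ke^{-Kh}dh.
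\]
Both operators commute with dilations. Each has the form $f\mapsto\int f(e^a\cdot)d\sigma(a)$, where $\sigma$ is a probability measure with
\begin{equation}\label{eq:sigma}
\int|a|e^{5|a|}d\sigma(a)\lesssim K^{-1}.
\end{equation}
So they are bounded on $L^2$, $L^4$, $H^1_m$, and $H^2_m$, and they preserve \eqref{eq:pointwise}, uniformly in $K$. We also have $\bS r^{-2}=r^{-2}$, which will matter when $m=0$.

\begin{lem}[Properties of $\bI$ and $\bS$]\label{lem:IS}\leavevmode
\begin{enumerate}
\item The operator $\Lambda\bS$ is bounded by $O(K)$ in each of the norms $\|f\|_{L^2}$, $\|f\|_{L^4}$, and $\|f/r\|_{L^2}$. It is skew-adjoint on $L^2$.
\item If $f\in L^2$ and $\bI f\in H^1_m$, then
\[
K\|r^{-1}(f-\bI f)\|_{L^2}+K\|r^{-1}(\bS f-\bI f)\|_{L^2}+\|\rd_r\bS f\|_{L^2}\lesssim\|\rd_r\bI f\|_{L^2}.
\]
\item If $f,\Lambda f\in H^1_m$, then $(\Lambda\bS f,f)_{\dH}=\|\bI f\|_{\dH}^2$.
\end{enumerate}
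\end{lem}

\begin{proof}
(1) We have
\begin{equation}\label{eq:LS}
\Lambda\bS=\int_0^\infty\frac{U_h-U_{-h}}{2\sinh h}Ke^{-Kh}dh.
\end{equation}
The three norms are $L^p(dx)$-norms of $e^{\alpha x}f(e^x)$, with $(\alpha,p)=(1,2),(\frac12,4),(0,2)$. In this variable, $\Lambda\bS$ is a principal value convolution whose kernel is, up to reflection, $Ke^{-K|h|+(1-\alpha)h}/(2\sinh h)$. This differs from $\frac K{2h}\mathbf 1_{|h|<1/K}$ by a function of $L^1$-norm $O(K)$. Truncated Hilbert transforms are uniformly bounded on $L^p(\R)$, so the bounds follow. Skew-adjointness follows from $U_h^*=U_{-h}$.

(2) Let $w=\bI f$ and $\zeta=f-w$. Integration by parts in $h$ gives
\begin{equation}\label{eq:resolvent}
\bI-1=K^{-1}r\rd_r\bI.
\end{equation}
Hence $K\|\zeta/r\|_{L^2}=\|\rd_rw\|_{L^2}$. The norms $\|g/r\|_{L^2}$ and $\|\rd_rg\|_{L^2}$ are invariant under $g\mapsto g(e^a\cdot)$, and $\|r^{-1}(w(e^a\cdot)-w)\|_{L^2}\le|a|\|\rd_rw\|_{L^2}$. The claim now follows from \eqref{eq:sigma}, part (1), and the identities
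\[
\bS f-w=\bS\zeta+(\bS w-w),\qquad\rd_r\bS f=\rd_r\bS w+r^{-1}(\Lambda\bS-\bS)\zeta.
\]

(3) The function $c(h)=(f(e^h\cdot),f)_{\dH}$ is even, so $(U_hf-U_{-h}f,f)_{\dH}=2c(h)\sinh h$. By \eqref{eq:LS},
\[
(\Lambda\bS f,f)_{\dH}=\int_0^\infty c(h)Ke^{-Kh}dh=\int_0^\infty\!\!\int_0^\infty c(h-h')K^2e^{-K(h+h')}dh\,dh'.
\]
The last expression is $\|\bI f\|_{\dH}^2$.
\end{proof}

\subsection{Correction near solitons}
The vector field $u\mapsto\Lambda u$ is tangent to $\cQ$, but $u\mapsto\Lambda\bS u$ need not be. We restore tangency by adding a small Hamiltonian vector field. Gradients are taken with respect to $(\cdot,\cdot)_r$.

\begin{lem}[Correction]\label{lem:corr}
There is $G_1\in C^1(L^2;\R)$ such that $Y=i\nabla G_1$ is continuous from $L^2$ to $H^2_m$ and
\begin{equation}\label{eq:Yq}
Y(q)=\Lambda q-\Lambda\bS q\qquad\text{for all }q\in\cQ.
\end{equation}
If $M[u]\le M$, then $|G_1(u)|\lesssim1$. Moreover, if $q\in\cQ$ has scale $\lmb$ and $\eps=u-q$, then
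\begin{equation}\label{eq:Ylip}
\|Y(u)-Y(q)\|_*\lesssim K^{-1}\Big(\|\eps\|_{L^4}^2+\Big\|\frac\eps{r+\lmb}\Big\|_{L^2}\Big).
\end{equation}
\end{lem}

\begin{proof}
For $m<0$ take $G_1=0$. Let $m\ge0$.

\textbf{Step 1.} The profile $\Gamma=\Lambda Q-\Lambda\bS Q$.

Let $\|\phi\|_{\cT}=\|\phi\|_{H^2_m}+\|\phi\|_*+\|r\phi\|_{L^2}$. We claim that $\|\Lambda^j\Gamma\|_{\cT}\lesssim_jK^{-1}$ for all $j\ge0$. With $f=\Lambda^{j+1}Q$,
\[
-\Lambda^j\Gamma=(\bS-1)f=\int\!\!\int_0^a(r\rd_rf)(e^b\cdot)\,db\,d\sigma(a).
\]
The function $r\rd_rf$ lies in $H^2_m$. It is smooth and vanishes at the origin, so its $*$-norm is finite too. Thus \eqref{eq:sigma} controls the first two parts of the norm. For the third, write $f=cr^{-2}+\tilde f$ with $|r\rd_r\tilde f|\lesssim_j r^{-3}$ on $(0,\infty)$; here $c=0$ unless $m=0$. Since $\bS r^{-2}=r^{-2}$, we get $|\Lambda^j\Gamma|\lesssim_jK^{-1}r^{-3}$, which suffices for $r\geq1$. This proves the claim.

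It follows that $p\mapsto\Gamma_p$ is smooth with values in $\cT$, and that it and its derivatives are $O(K^{-1})$ on compact sets. The functions $Q$ and $\Gamma$ are real, and $(Q,\Gamma)_r=0$ by skew-adjointness. Therefore
\begin{equation}\label{eq:orth}
(Q_p,i\Gamma_p)_r=(Q_p,i\rd_\lmb\Gamma_p)_r=(Q_p,i\rd_\gmm\Gamma_p)_r=0.
\end{equation}

\textbf{Step 2.} A functional at unit scale.

Fix a nonzero $\varphi\in C_c^\infty(1,2)$ with $\varphi\ge0$, and let $\ell(u)=(\int u\varphi,\int ur\varphi)\in\mathbb C^2$. The real components of $\ell(u)$ are $(u,\varphi_j)_r$, where $\varphi_j=\varphi,i\varphi,r\varphi,ir\varphi$.

Let $\alpha(\lmb)$ be the mean of $r$ under the probability measure proportional to $Q_{\lmb,0}\varphi\,rdr$. Then $\alpha'(\lmb)$ is the covariance of $r$ and
\[
\rd_\lmb\log Q_{\lmb,0}=\frac{m+1}\lmb-\frac{(2m+2)\lmb^{2m+1}}{\lmb^{2m+2}+r^{2m+2}}.
\]
Both functions increase strictly in $r$, so $\alpha'>0$. Hence
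\[
\Pi(c_1,c_2)=\big(\alpha^{-1}(\Re(c_2/c_1)),\arg c_1\big)
\]
is smooth on the open set $\Omega=\{c_1\ne0,\ \Re(c_2/c_1)\in\alpha((0,\infty))\}$. It satisfies $\Pi(\ell(Q_p))=p$ for every $p$.

Choose $\vartheta\in C_c^\infty(\Omega;\R)$, independent of $K$ and invariant under $c\mapsto e^{i\gmm}c$, with $\int_\R\vartheta(\ell(U_aQ))da=1$. Set
\[
\Psi(c)=-i\vartheta(c)\Gamma_{\Pi(c)},\qquad g(u)=(u,\Psi(\ell(u)))_r.
\]
Then $\|\Psi\|_{C^2(\mathbb C^2;\cT)}\lesssim K^{-1}$ and
\[
\nabla g(u)=\Psi(\ell(u))+\sum_{j=1}^4(u,\rd_j\Psi(\ell(u)))_r\,\varphi_j.
\]
By \eqref{eq:orth}, the sum vanishes at $u=Q_p$, so
\begin{equation}\label{eq:gq}
i\nabla g(Q_p)=\vartheta(\ell(Q_p))\Gamma_p.
\end{equation}
Since $|(f,\phi)_r|\lesssim\|f/(1+r)\|_{L^2}\|\phi\|_{\cT}$, on bounded subsets of $L^2$ we also have
\begin{equation}\label{eq:glip}
\|\nabla g(v)-\nabla g(v')\|_{\cT}\lesssim K^{-1}\|(v-v')/(1+r)\|_{L^2}.
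\end{equation}

\textbf{Step 3.} Integration over scales.

Define $G_1(u)=\int_\R g(U_au)da$. Choose $c_0>0$ so that $\Psi(c)=0$ for $|c|\le2c_0$. Only the set $\mathcal A(u)=\{a:|\ell(U_au)|\ge2c_0\}$ contributes to the integral. Since $|\ell(U_au)|\lesssim\|u\|_{L^2(e^a<r<2e^a)}$, this set has measure $O(M[u])$, and it is bounded locally uniformly in $u\in L^2$. It follows that $|G_1(u)|\lesssim1$, that $G_1$ is $C^1$, and that
\[
Y(u)=i\int_\R U_{-a}\nabla g(U_au)\,da
\]
is continuous with values in $H^2_m$. By \eqref{eq:gq} and the normalization of $\vartheta$, we have $Y(Q_p)=\Gamma_p$. Also $Y(0)=0$. This proves \eqref{eq:Yq}.

Since $\|U_{-a}\phi\|_*=e^{-a}\|\phi\|_*$, \eqref{eq:glip} gives
\[
\|Y(u)-Y(q)\|_*\lesssim K^{-1}\int_{\mathcal A(u)\cup\mathcal A(q)}\Big\|\frac\eps{r+e^a}\Big\|_{L^2}da.
\]
Let $a$ lie in the domain of integration. If $|\ell(U_aq)|\ge c_0$, then $q\neq0$ and $e^a\sim\lmb$. Otherwise $|\ell(U_a\eps)|\ge c_0$, so $1\lesssim\|U_a\eps\|_{L^4}^2=e^a\|\eps\|_{L^4}^2$. In that case the integrand is $\lesssim e^{-a}\lesssim\|\eps\|_{L^4}^2$. This proves \eqref{eq:Ylip}.
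\end{proof}

\subsection{The truncated virial identity}
Our substitute for the virial functional is
\[
G(u)=\tfrac12(-i\Lambda\bS u,u)_r+G_1(u).
\]
It satisfies $|G(u)|\lesssim K$ when $M[u]\le M$.

\begin{lem}[Truncated virial identity]\label{lem:identity}
If $u$ is an $L^2$-solution on $I$, then $\bI u\in L^2_{\mathrm{loc}}(I;H^1_m)$. The function $G(u(t))$ is locally absolutely continuous, with derivative
\[
\cD(u)\coloneqq\|\bI u\|_{\dH}^2+\cP'(u)\Lambda\bS u+E'[u]Y(u).
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:IS}(3), a Schwartz solution of $i\rd_tv=\bH v+F$ satisfies
\[
\rd_t\tfrac12(-i\Lambda\bS v,v)_r=\|\bI v\|_{\dH}^2+(F,\Lambda\bS v)_r.
\]
On a compact interval, approximate the datum of $u$ in $L^2$, and $\cN(u)$ in $L^{4/3}_{t,x}$, by smooth compactly supported equivariant functions. By the Strichartz estimates, the corresponding linear solutions $v_n$ converge to $u$ in $C_tL^2\cap L^4_{t,x}$. The integrated identity for $v_n-v_{n'}$ and Lemma \ref{lem:IS}(1) show that $\bI v_n$ is Cauchy in $L^2_t\dH$. We may therefore pass to the limit, which gives the first two terms of $\cD(u)$.

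For $G_1$, note that $u\in C_tL^2\cap W^{1,1}_{t,\mathrm{loc}}H^{-2}$ and that $\nabla G_1:L^2\to H^2_m$ is continuous. Mollification in time then justifies the chain rule $\rd_tG_1(u)=(\rd_tu,\nabla G_1(u))_r=E'[u]Y(u)$.
\end{proof}

\subsection{Coercivity of the derivative}
The last lemma concerns a single time.

\begin{lem}[Coercivity of $\cD$]\label{lem:coer}
Let $K$ be sufficiently large in terms of $m$ and $M$. Let $u\in L^2\cap L^4$ satisfy $M[u]\le M$, $\bI u\in H^1_m$, and \eqref{eq:pointwise} with a number $Z$. Set $\bd=\inf_{q\in\cQ}\|\bI(u-q)\|_q$. Then
\begin{equation}\label{eq:static}
\inf_{q\in\cQ}\|u-q\|_{L^4}^2\lesssim\bd+Z^2,\qquad|E'[u]\phi|\lesssim(\bd+Z^2)\|\phi\|_*\quad(\phi\in H^2_m).
\end{equation}
Moreover, for some $c,C>0$ depending only on $m$ and $M$,
\begin{equation}\label{eq:coer}
\cD(u)\ge c\,\bd^2-CZ^4.
\end{equation}
\end{lem}

\begin{proof}
Fix any $q\in\cQ$, with scale $\lmb$, and set
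\[
\eps=u-q,\quad w=\bI\eps,\quad d=\|w\|_q,\quad\zeta_1=\eps-w,\quad\zeta_2=\bS\eps-w,\quad\omega=r\rd_r\bS\eps.
\]
By Lemma \ref{lem:IS}(2),
\begin{equation}\label{eq:zeta}
\|\zeta_1/r\|_{L^2}+\|\zeta_2/r\|_{L^2}\lesssim K^{-1}d,\qquad\|\omega/r\|_{L^2}\lesssim d.
\end{equation}
Each function in the list $\mathcal B=\{q,\Lambda q,w,\zeta_1,\zeta_2\}$ has $L^2$-norm $O(1)$ and obeys \eqref{eq:pointwise}. In addition $|q|+|\Lambda q|\lesssim(r+\lmb)^{-1}$. With the radial Sobolev and Gagliardo--Nirenberg inequalities, this gives
\begin{equation}\label{eq:w}
\|r^{1/2}w\|_{L^\infty}^2\lesssim d,\qquad\|wf\|_{L^2}\lesssim d\quad\text{for }f\in\{q,\Lambda q,w\}.
\end{equation}

\textbf{Step 1.} Multilinear estimates.

Let $\cM$ be one of the forms $\cM_k$, evaluated at an arbitrary $g$ in one slot and at members of $\mathcal B$ in the others. We claim:
\begin{enumerate}
\item[(a)] If one of these members is $\zeta_1$ or $\zeta_2$, then $|\cM|\lesssim(K^{-1}d+Z^2)\|g/r\|_{L^2}$.
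\item[(b)] If none is $\zeta_1$ or $\zeta_2$, and at least one is $w$, then $|\cM|\lesssim d\,\|g/r\|_{L^2}$.
\end{enumerate}

For (a), the local form is bounded by $\int|g||\zeta_j|(r^{-2}+Z^2r^{-1})$, and we use \eqref{eq:zeta}. In the nonlocal forms, we bound the kernel by $|x_i|^{-1}|x_{i'}|^{-1}$, where $x_i$ and $x_{i'}$ are the variables of $g$ and $\zeta_j$ (possibly the same). This gives $|\cM|\lesssim\|g/r\|_{L^2}\|\zeta_j/r\|_{L^2}$.

For (b), the local form requires $\|rwf_1f_2\|_{L^2}\lesssim d$ for $f_1,f_2\in\{q,\Lambda q,w\}$. If $f_1=f_2=w$, use the first bound in \eqref{eq:w}. Otherwise one of $rf_1,rf_2$ is bounded, and we use the second.

In the nonlocal forms, let $f$ be the function paired with $g$. Let $n$ be the product of the two functions in any one of the other pairs. Integrating in all variables except that of $g$, and using $\|\max(r,|\cdot|)^{-2}\|_{L^2(\R^2)}\sim r^{-1}$, we find
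\[
|\cM|\lesssim\int|g||f|\min\{r^{-2},r^{-1}\|n\|_{L^2}\}.
\]
If we can choose $n$ containing $w$, then $\|n\|_{L^2}\lesssim d$ and (b) follows. Otherwise $f=w$ and $\|n\|_{L^2}\lesssim\lmb^{-1}$. The minimum is then $\lesssim r^{-1}(r+\lmb)^{-1}$, and (b) follows from the definition of $d$.

\textbf{Step 2.} Proof of \eqref{eq:static}.

We have $\|\zeta_1\|_{L^4}^4\lesssim\int|\zeta_1|^2(r^{-2}+Z^2r^{-1})\lesssim d^2+Z^2d$. With \eqref{eq:zeta} and \eqref{eq:w}, this gives
\begin{equation}\label{eq:eps}
\|\eps\|_{L^4}^2+\|\eps/(r+\lmb)\|_{L^2}\lesssim d+Z^2.
\end{equation}
Define $\cP_q(f)=\cP(q+f)-\cP(q)-\cP'(q)f$. Since $E'[q]=0$,
\[
E'[u]\phi=(w,\phi)_{\dH}+(\zeta_1/r,r\bH\phi)_r+\cP_q'(w+\zeta_1)\phi.
\]
Step 1 with $g=\phi$ applies to the last term. Hence
\begin{equation}\label{eq:Eprime}
|E'[u]\phi|\lesssim(d+Z^2)\|\phi\|_*.
\end{equation}
Taking the infimum over $q$ proves \eqref{eq:static}.

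\textbf{Step 3.} Comparison of $\cD(u)$ with an energy.

Polarizing Lemma \ref{lem:IS}(3) gives
\[
2(\bH\bI q,\bI\eps)_r=(\bH\Lambda\bS q,\eps)_r+(\bH q,\Lambda\bS\eps)_r.
\]
This holds for smooth compactly supported $\eps$, and so for all $\eps\in L^2$ by continuity. Since $\bH q=-\cN(q)$, it follows that
\[
\|\bI u\|_{\dH}^2=\|w\|_{\dH}^2+(u,\bH\Lambda\bS q)_r-\cP'(q)\Lambda\bS\eps.
\]
Using \eqref{eq:Yq}, we obtain
\[
\cD(u)=\|w\|_{\dH}^2+\cP_q'(\eps)\Lambda\bS\eps+E'[u]\Lambda q+E'[u](Y(u)-Y(q)).
\]

Let $R_q(f)=\cP'(q+f)\Lambda q-\cP'(q)\Lambda q-\cP''(q)[f,\Lambda q]$. We need three identities:
\begin{gather*}
E'[u]\Lambda q=R_q(\eps),\qquad\cP_q'(\bS\eps)\Lambda\bS\eps+R_q(\bS\eps)=2\cP_q(\bS\eps),\\
2E[q+w]=\|w\|_{\dH}^2+2\cP_q(w).
\end{gather*}
The first uses $E'[q]=0$ and the derivative of $\bH U_aq+\cN(U_aq)=0$ at $a=0$. For the second, apply \eqref{eq:euler} to $q+s\bS\eps$ and keep the terms of degree at least two in $s$. This is allowed by Lemma \ref{lem:IS}(1). The third follows from $E[q]=0$ and $E'[q]=0$. Together they yield
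\[
\cD(u)=2E[q+w]+\mathcal E+E'[u](Y(u)-Y(q)),
\]
where
\[
\mathcal E=\big(\cP_q'(\eps)-\cP_q'(\bS\eps)\big)\Lambda\bS\eps+\big(R_q(\eps)-R_q(\bS\eps)\big)+2\big(\cP_q(\bS\eps)-\cP_q(w)\big).
\]

Substitute $\eps=w+\zeta_1$, $\bS\eps=w+\zeta_2$, and $\Lambda\bS\eps=w+\zeta_2+\omega$. Then $\mathcal E$ is a linear combination of forms $\cM_k$ with arguments in $\mathcal B\cup\{\omega\}$. In each term, some $\zeta_j$ occurs, $\omega$ occurs at most once, and at least two slots are filled from $\{w,\zeta_1,\zeta_2,\omega\}$. If $\omega$ occurs, apply (a) with $g=\omega$. Otherwise apply (a) or (b) with $g=\zeta_j$. By \eqref{eq:zeta}, we get $|\mathcal E|\lesssim K^{-1}d^2+Z^2d$.

By \eqref{eq:Eprime}, \eqref{eq:Ylip}, and \eqref{eq:eps}, we also have $|E'[u](Y(u)-Y(q))|\lesssim K^{-1}(d+Z^2)^2$. Thus
\begin{equation}\label{eq:DE}
\cD(u)\ge2E[q+w]-C(K^{-1}d^2+Z^2d+Z^4).
\end{equation}

\textbf{Step 4.} Completion of the proof.

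We first note that
\begin{equation}\label{eq:qq}
\|r\rd_r(q-q')\|_{\dH}\lesssim\|q-q'\|_{\dH}\qquad\text{for all }q,q'\in\cQ.
\end{equation}
This follows by scaling if one of them is zero. Otherwise we may assume that $q=Q$ and that $q'=Q_p$ has scale at least $1$. The left side is then $\lesssim\min\{1,\mathrm{dist}(p,(1,0))\}$. The right side is bounded below by a multiple of the same quantity. Indeed, $\Lambda Q$ and $iQ$ are linearly independent, $Q_p\ne Q$ for $p\ne(1,0)$, and $\|Q_p\|_{\dH}\to0$ as the scale tends to infinity.

By Lemma \ref{lem:KKO}, there is $q'\in\cQ$ with $\|q+w-q'\|_{q'}\lesssim E[q+w]^{1/2}$. In particular $\|q-q'\|_{\dH}\lesssim E[q+w]^{1/2}+d$. Now
\[
\bI(u-q')=(q+w-q')+(\bI-1)(q-q').
\]
By \eqref{eq:resolvent} and \eqref{eq:qq}, the last term has $\|\cdot\|_{q'}$-norm $\lesssim K^{-1}\|q-q'\|_{\dH}$. Therefore $\bd\lesssim E[q+w]^{1/2}+K^{-1}d$, and \eqref{eq:DE} gives
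\[
\cD(u)\ge c\,\bd^2-C(K^{-1}d^2+Z^2d+Z^4).
\]
This holds for every $q\in\cQ$, so we may let $d\to\bd$. Taking $K$ large and using Young's inequality proves \eqref{eq:coer}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:spacetime} and Theorem \ref{thm:strichartz}]
Fix $K$ as in Lemma \ref{lem:coer}. By Proposition \ref{prop:pointwise} and Lemma \ref{lem:identity}, that lemma applies to $u(t)$ for almost every $t$. The function $\bd(t)$ is measurable, as the infimum may be taken over a countable subset of $\cQ$. On any $[t_1,t_2]\subset I$,
\[
c\int_{t_1}^{t_2}\bd^2dt\le G(u(t_2))-G(u(t_1))+C\int_IZ^4dt\le C(m,M).
\]
By \eqref{eq:static}, we may take $\Theta=C(\bd+Z^2)$. Theorem \ref{thm:strichartz} follows from \eqref{eq:A}.
\end{proof}

\section{Proof of Theorem \ref{thm:main} when $m\ge0$}\label{sec:resolution}

We first obtain \eqref{eq:finite} and \eqref{eq:global} with parameters that need not be continuous. We improve the choice in Section \ref{sec:mod}.

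\begin{proof}[Proof of \eqref{eq:global} assuming \eqref{eq:finite}]
After a time translation, $u$ is defined on $[1,\infty)$, where its $L^4_{t,x}$-norm is infinite. So $\mathcal Cu$ is a solution on $[-1,0)$ that blows up at time $0$. We apply \eqref{eq:finite} to it and transform back:
\begin{equation}\label{eq:pc}
u(t)-e^{ir^2/4t}\big(Q_{\lmb(t),\gmm(t)}+t^{-1}z^*(r/t)\big)\to0\text{ in }L^2,\qquad\lmb(t)=t\cdot o(t^{-1/2}).
\end{equation}
Since $\lmb^2/t\to0$, the phase $e^{ir^2/4t}$ can be removed from the soliton by dominated convergence. For $f\in L^2(\R^2)$, with unitary Fourier transform $\hat f$, recall that
\begin{equation}\label{eq:free}
e^{it\Delta}f-(2it)^{-1}e^{i|x|^2/4t}\hat f(x/2t)\to0\text{ in }L^2.
\end{equation}
The Fourier transform maps $(-m-2)$-equivariant functions onto themselves. Defining $u^*$ in that class by $(2i)^{-1}\widehat{u^*}(\cdot/2)=z^*$ gives \eqref{eq:global}.
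\end{proof}

\subsection{Decomposition of finite-time blow-up solutions}
Let $T<\infty$. Take $z^*$ from Lemma \ref{lem:outer}, and set $u(T)=z^*$ and $v(t)=u(t)-z^*$. Since $\rd_t(u,\phi)_r=E'[u](i\phi)$, \eqref{eq:B} gives
\begin{equation}\label{eq:slow}
|(u(t')-u(t),\phi_{\lmb,\gmm})_r|\le\frac{\sqrt{t'-t}}\lmb\|\Theta\|_{L^2(t,T)}\|\phi\|_*
\end{equation}
for $t<t'\le T$ and $\phi\in C_c^\infty(0,\infty)$. Note that $\|\Theta\|_{L^2(t,T)}\to0$ as $t\to T$.

\begin{lem}[Weak limits are solitons]\label{lem:weak}
Let $t_n\to T$, and let $\flat$ refer to parameters $(\lmb_n,\gmm_n)$. If $v(t_n)^\flat\weakto v_\infty\ne0$ in $L^2$, then $\lmb_n^2=o(T-t_n)$ and $v_\infty\in\cQ$.
\end{lem}

\begin{proof}
If $(T-t_n)/\lmb_n^2$ were bounded along a subsequence, \eqref{eq:slow} with $t'=T$ would give $v_\infty=0$. This proves the first claim. In particular $\lmb_n\to0$, so $(z^*)^\flat\weakto0$ and $u(t_n)^\flat\weakto v_\infty$.

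Choose $t_n'\in(t_n,t_n+\lmb_n^2)$ such that \eqref{eq:A} holds at $t_n'$ and $\lmb_n\Theta(t_n')\le\|\Theta\|_{L^2(t_n,T)}$. By scaling, there are $q_n\in\cQ$ with $\|u(t_n')^\flat-q_n\|_{L^4}\to0$. By \eqref{eq:slow}, $u(t_n')^\flat\weakto v_\infty$. Hence $q_n\weakto v_\infty$, and so $v_\infty\in\cQ$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:finite}]
\textbf{Step 1.} The concentrated mass.

By weak convergence, $\|v(t)\|_{L^2}^2\to M_*\coloneqq M[u]-M[z^*]$. We have $M_*>0$, since otherwise $u(t)$ would converge in $L^2$ and extend past $T$.

Since $\Theta\in L^2$ and $(T-t)^{-1}$ is not integrable, \eqref{eq:A} provides $t_n\to T$ and $q_n\in\cQ$ with $\sqrt{T-t_n}\|u(t_n)-q_n\|_{L^4}^2\to0$. Let $\rho_n=R_n\sqrt{T-t_n}$, where $R_n\to\infty$ so slowly that $\rho_n\to0$ and
\[
\|u(t_n)-q_n\|_{L^2(r<\rho_n)}^2\lesssim\rho_n\|u(t_n)-q_n\|_{L^4}^2\to0.
\]
By Lemma \ref{lem:outer}, $v(t_n)-\mathbf 1_{r<\rho_n}q_n\to0$ in $L^2$. Therefore
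\begin{equation}\label{eq:mass}
M_*\le M[Q],\qquad(v(t_n),q_n)_r\to M_*>0.
\end{equation}

\textbf{Step 2.} Convergence along all times.

The function $\beta(t)=\sup_p(v(t),Q_p)_r$ is continuous, bounded, and nonnegative. So its limit points as $t\to T$ form an interval. By \eqref{eq:mass}, this interval contains a positive number.

Suppose that $\beta(s_n)\to\beta_0>0$ for some $s_n\to T$. Choose $p_n$ with $(v(s_n),Q_{p_n})_r\to\beta_0$, and let $\flat$ refer to $p_n$. Along a subsequence, $v(s_n)^\flat\weakto v_\infty$ with $(v_\infty,Q)_r=\beta_0$. By Lemma \ref{lem:weak}, $v_\infty$ is a soliton. Hence $\beta(s_n)\ge(v(s_n)^\flat,v_\infty)_r\to M[Q]$.

Thus no limit point lies in $(0,M[Q])$, and so $\liminf_{t\to T}\beta(t)\ge M[Q]$. Since $M_*\le M[Q]$, we conclude that
\[
\inf_p\|v(t)-Q_p\|_{L^2}^2=\|v(t)\|_{L^2}^2+M[Q]-2\beta(t)\to0.
\]
Almost minimizing parameters give the convergence in \eqref{eq:finite}. Lemma \ref{lem:weak} then gives $\lmb(t)^2=o(T-t)$.
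\end{proof}

\subsection{Modulation parameters and spacetime bounds}\label{sec:mod}
Now let $T\le+\infty$. Let $z(t)$ denote $z^*$ or $e^{it\Delta^{(-m-2)}}u^*$, and let $\tilde p(t)=(\tilde\lmb,\tilde\gmm)$ be the parameters found above. For each $R$ we have $\|z(t)\|_{L^2(r<R\tilde\lmb)}\to0$; in the global case this uses \eqref{eq:free}. So $u(t)$, renormalized by $\tilde p(t)$, converges to $Q$ in $L^2_{\mathrm{loc}}(\R^2)$.

Fix a real $\cZ_1\in C_c^\infty(0,1)$ with $(Q,\cZ_1)_r\ne0$ and $(\Lambda Q,\cZ_1)_r\ne0$, and let $\cZ_2=i\cZ_1$. By the implicit function theorem, for $t$ near $T$ there is a unique $p(t)=(\lmb,\gmm)$ within a fixed small distance of $\tilde p(t)$ such that
\begin{equation}\label{eq:ortho}
(u(t)-Q_{p(t)},(\cZ_k)_{p(t)})_r=0,\qquad k=1,2.
\end{equation}
Moreover $\mathrm{dist}(p(t),\tilde p(t))\to0$, so \eqref{eq:finite} or \eqref{eq:global} holds with $p(t)$. From now on $\flat$ refers to $p(t)$.

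Since $u-z$ is continuous in $L^2$, the local oscillation of $\tilde p$ tends to zero as $t\to T$. By uniqueness, $p(t)$ is therefore locally a $C^1$ function of $u(t)\in H^{-2}$, and so it is locally absolutely continuous. Differentiating \eqref{eq:ortho} gives
\[
\tfrac{\lmb_t}\lmb(u^\flat,\Lambda\cZ_k)_r-\gmm_t(u^\flat,i\cZ_k)_r=E'[u]\big(i(\cZ_k)_p\big).
\]
The matrix on the left tends to an invertible one. By \eqref{eq:B},
\begin{equation}\label{eq:mod}
|\lmb_t|+\lmb|\gmm_t|\lesssim\Theta.
\end{equation}

Next we show that $Q_{p(t)}$ is, up to a constant, the best approximation in $\cQ$.

\begin{lem}[Almost best approximation]\label{lem:best}
There is $\eta>0$ with the following property. Let $M[f]\le M$ and $\|f-Q\|_{L^2(r<1)}\le\eta$, and set $\delta=\sum_k|(f-Q,\cZ_k)_r|$. Then, for all $q\in\cQ$,
\[
\|f-Q\|_{L^4}\lesssim\|f-q\|_{L^4}+\delta,\qquad\|f-Q\|_{\dH}\lesssim\|f-q\|_q+\delta.
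\]
\end{lem}

\begin{proof}
It suffices to bound the two norms of $q-Q$. Suppose that $q=Q_p$, with $p$ in a fixed small neighborhood of $(1,0)$. Then both norms are
\[
\lesssim\mathrm{dist}(p,(1,0))\lesssim\sum_k|(q-Q,\cZ_k)_r|\lesssim\delta+\|f-q\|_{L^2(r<1)},
\]
which suffices.

For all other $q$, let $\mu$ be the minimum of $1$ and the scale of $q$. Then $\|q-Q\|_{L^2(r<\mu)}\ge2\eta$ for a fixed $\eta>0$. Indeed, this quantity is continuous in $p$, is positive by analyticity, and tends to $\|Q\|_{L^2(r<1)}$ as the scale tends to $0$ or $\infty$. Hence $\eta\le\|f-q\|_{L^2(r<\mu)}\lesssim\mu^{1/2}\|f-q\|_{L^4}$. It follows that
\[
\|q-Q\|_{L^4}^2+\|q-Q\|_{\dH}\lesssim\mu^{-1}\lesssim\|f-q\|_{L^4}^2\lesssim\|f-q\|_{\dH}.\qedhere
\]
\end{proof}

Apply the lemma to $f=u(t)^\flat$, for which $\delta=0$. By \eqref{eq:A}, $\|u-Q_p\|_{L^4}^2\lesssim\Theta$ for almost every $t$ near $T$. Together with \eqref{eq:mod}, this proves \eqref{eq:bounds}.

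\subsection{Convergence in the energy space}
Finally, let $u$ be a nonscattering $H^1_m$-solution on $[1,\infty)$. In this subsection constants may also depend on $E[u]$. Since $|\rd_ru-\bD_uu|\lesssim|u|/r$, the function $\psi=r^{1/2}u$ is bounded in $H^1((\frac18,\infty);dr)$, uniformly in time. In particular it is bounded pointwise there. Set $f=u-z$.

\textbf{Step 1.} Regularity of the radiation.

By \eqref{eq:pc}, $g(t,y)=te^{-ity^2/4}u(t,ty)$ converges to $z^*$ in $L^2_{\mathrm{loc}}(0,\infty)$. The function
\[
t^{-1}\rd_yg+\tfrac i2yg=te^{-ity^2/4}(\rd_ru)(t,ty)
\]
is bounded in $L^2(y>1/t)$ and tends to $\frac i2yz^*$ in distributions. So $yz^*\in L^2$, that is, $u^*\in H^1_{-m-2}$. Applying \eqref{eq:free} to the gradient of the free wave, and using $m+2\ne0$, we get
\begin{equation}\label{eq:z}
\|\rd_rz\|_{L^2(r<t^{3/4})}+\|z/r\|_{L^2}\to0,\qquad\|\rd_rz\|_{L^2}\to\|u^*\|_{\dot H^1_{-m-2}}.
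\end{equation}

\textbf{Step 2.} The exterior region.

Let $\Phi=r^{1/2}f$ and $\psi_1=\mathbf 1_{r>1/8}\rd_r\Phi$. Then $\psi_1$ is continuous and bounded in $\sL^2$. For $r>\frac18$, \eqref{eq:psi} and \eqref{eq:V} give
\[
|(i\rd_t+\rd_r^2)\psi_1|\lesssim(r^{-2}+r^{-1}|\psi|^2)(|\psi|+|\rd_r\psi|)+r^{-3/2}(|z|+|\rd_rz|).
\]
The right side is $O(\rho^{-1})$ in $\sL^1(\rho,\infty)$ for $\rho\ge\frac18$. So Lemma \ref{lem:inout} applies on $[1,t_2]$ with $B\lesssim1$. Let $t_2\to\infty$ along a sequence for which $e^{-it_2\rd_r^2}\psi_1(t_2)$ converges weakly. As in Lemma \ref{lem:outer}, we obtain
\[
\lim_{N\to\infty}\sup_{t\ge1}\|P_{>N}\psi_1(t)\|_{\sL^2(1,\infty)}=0.
\]
For $\rho=t^{3/4}$, write $\psi_1=(1-\kappa_\rho)\psi_1+\rd_r(\kappa_\rho\Phi)-\kappa_\rho'\Phi$. For fixed $N\geq1$, \eqref{eq:mismatch} and \eqref{eq:global} give
\[
\|P_{\le N}\psi_1(t)\|_{\sL^2(\rho,\infty)}\lesssim(N\rho)^{-1}+N\|\Phi(t)\|_{\sL^2(\rho/4,\infty)}\to0.
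\]
Hence $\|\rd_rf\|_{L^2(r>t^{3/4})}\to0$, and so
\begin{equation}\label{eq:ext}
\|\bD_uu-\rd_rz\|_{L^2(r>t^{3/4})}\to0.
\end{equation}

\textbf{Step 3.} The interior region.

We use the localized virial identity, as in \cite{LS,D1}. Let $\nu=m+A_\theta[u]$ and $b(r)=\int_0^r\chi(r'/\rho)dr'$, with $\rho\ge1$ fixed. Since $\rd_r(\nu^2/r^2+A_t)=-2\nu^2/r^3$, the identity reads
\begin{align*}
\rd_t\int b\,\Im(\bar u\rd_ru)=\int\Big\{&2b'|\rd_ru|^2+\frac{2b\nu^2}{r^3}|u|^2\\
&-\frac12\Big(b'+\frac br\Big)|u|^4-\frac12|u|^2\Delta^{(0)}\Big(b'+\frac br\Big)\Big\}.
\end{align*}
We have $b=r$ for $r\le\rho$, $\int_{r>\rho}|u|^4\lesssim\rho^{-1}$, and
\[
|\bD_uu|^2=|\rd_ru|^2+r^{-2}\nu^2|u|^2-\tfrac12|u|^4-r^{-1}\rd_r(\nu|u|^2).
\]
So the right side of the identity equals $2\int\chi(r/\rho)|\bD_uu|^2+O(\rho^{-1})$. Also $\int b\,\Im(\bar u\rd_ru)=\int b\,\Im(\bar u\bD_uu)=O(\rho)$. Averaging over $[\tau,2\tau]$ with $\rho=(2\tau)^{3/4}$ shows that
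\[
\liminf_{t\to\infty}\|\bD_uu\|_{L^2(r<t^{3/4})}^2=0.
\]
By \eqref{eq:z}, \eqref{eq:ext}, and conservation of energy, the same quantity converges to $2E[u]-\|u^*\|_{\dot H^1_{-m-2}}^2$. This limit is therefore zero. We obtain the formula for $E[u]$, and also $\bD_uu-\rd_rz\to0$ in $L^2$.

\textbf{Step 4.} Completion of the proof.

We have
\[
\bD_ff=(\bD_uu-\rd_rz)+\frac\nu rz+\frac{A_\theta[u]-A_\theta[f]}rf,\qquad|A_\theta[u]-A_\theta[f]|\lesssim r\|z/r\|_{L^2}.
\]
Hence $E[f(t)]\to0$. By Lemma \ref{lem:KKO}, there are $q(t)\in\cQ$ with $\|f-q\|_q\to0$. By \eqref{eq:global}, $f^\flat\to Q$ in $L^2$, so Lemma \ref{lem:best} applies to $f^\flat$ for large $t$. By \eqref{eq:ortho}, we have $\delta\lesssim\lmb\|z/r\|_{L^2}$ there. Scaling back,
\[
\|f-Q_{\lmb,\gmm}\|_{\dH}\lesssim\|f-q\|_q+\|z/r\|_{L^2}\to0.
\]
The proof of Theorem \ref{thm:main} is complete.\qed

\end{document}
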